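\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\ind}{\mathrm{ind}}

\title[Logarithmic bounds on Artin representations]{Logarithmic exponent bounds on the number of Artin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are $O_n(X^{C\log n})$ Artin representations over $\Q$ of dimension $n$ and conductor at most $X$, where $C$ is absolute. The best previous exponents were $C(\log n)^2$ for permutation representations (number fields) and $\exp(C(\log n)^2)$ for rational representations (algebraic tori). The main ingredient is a bound on the number of $G$-extensions with restricted ramification, whose exponent for small groups $G$ is roughly the square root of the degree. This rests on an iterated determinant method that needs no information about subvarieties beyond a trivial point count.
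\end{abstract}

\maketitle

\section{Introduction}

For $n\geq 2$ and $X\geq 1$, write
\[
\mathcal{A}_n(X):=\{\rho\colon \mathrm{Gal}(\overline{\Q}/\Q)\to \mathrm{GL}_n(\CC) \text{ continuous}: \mathfrak{f}(\rho)\leq X\}/\simeq,
\]
where $\mathfrak f(\rho)$ is the Artin conductor. Write $\mathcal{F}_n(X)$ for the set of degree $n$ fields $K\subseteq\overline\Q$ with $|\Disc(K)|\leq X$. The discriminant of a field is the conductor of its permutation representation, so $\#\mathcal F_n(X)\ll_n\#\mathcal A_n(X)$.

For number fields, the exponent of $X$ has been lowered from Schmidt's $(n+2)/4$ \cite{Schmidt} to $\exp(C\sqrt{\log n})$ by Ellenberg and Venkatesh \cite{EV}, to $C(\log n)^3$ by Couveignes \cite{Couveignes}, and to $C(\log n)^2$ by Lemke Oliver and Thorne \cite{LOT}. Lemke Oliver \cite{LO} reached $C\log n$ for primitive Galois groups other than $A_n$ and $S_n$, and a bounded exponent for solvable groups and several other families.

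Much less is known about other representations. Small dimensions have been studied individually, for instance in \cite{Duke,Leshin}. In general dimension, the closest earlier result we know is that of Lee \cite{Lee}, who obtains the exponent $\exp(C(\log n)^2)$ for algebraic tori, hence for representations defined over $\Q$. Our main theorem treats all representations, with an exponent smaller than was known even for number fields.

\begin{theorem}\label{thm:artin}
There is an absolute constant $C$ such that $\#\mathcal A_n(X)\ll_n X^{C\log n}$ for all $n\geq 2$ and $X\geq 1$.
\end{theorem}

Dirichlet characters show that the exponent must be at least $2$. Over a number field $k$, induction to $\Q$ gives the exponent $C\log(n[k:\Q])$.

\begin{corollary}\label{cor:tori}
Up to isomorphism, there are $O_n(X^{C\log n})$ algebraic tori over $\Q$ of dimension $n\geq 2$ and Artin conductor at most $X$.
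\end{corollary}

One step in the proof is the special case $\#\mathcal F_n(X)\ll_n X^{C\log n}$ (Theorem \ref{thm:fields}). However, bounds on $\#\mathcal F_n(X)$ alone lead to something much weaker than Theorem \ref{thm:artin}.

\begin{example}
For an odd prime $p$, the group $p^{1+2}\rtimes\mathrm{SL}_2(\F_p)$ has a primitive representation of dimension $p$. Its projective image $\F_p^2\rtimes \mathrm{SL}_2(\F_p)$ cannot act faithfully on fewer than $p^2$ points. A representation of this type with conductor $X$ gives a field of degree $p^2$ with discriminant about $X^{cp}$. Even the conjectural bound $\#\mathcal F_n(X)\ll_n X$ would then give only an exponent linear in the dimension.
\end{example}

We overcome this with the following estimate. Recall that a \emph{base} for a permutation group is a set of points with trivial pointwise stabilizer.

\begin{theorem}\label{thm:sqrt}
Let $G$ be a transitive group of degree $n\geq 2$ with a base of size $b$. Let $k$ be a number field of degree $d$, let $\mathfrak r$ be a squarefree ideal of $k$, and put
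\[
R:=|\Disc(k)|\cdot|\mathfrak r|,\qquad \Lambda:=\log(d|G|).
\]
The number of $G$-extensions $K/k$ unramified at all finite primes not dividing $\mathfrak r$ is
\[
\ll_{n,d} R^{170\sqrt{n\Lambda}+9b^2\Lambda}.
\]
\end{theorem}

The invariant-theoretic bounds of \cite{Dummit,LO} record $n$ algebraically independent invariants of a small integer of $K$, and in general give an exponent of $R$ at least linear in $n$. Going below this threshold is singled out in \cite{LO-Galois} as an obstacle already for $\F_p\rtimes\F_p^\times$.

We use instead a large space of invariants of high degree, which vanish to nearly the average order along the eigenspaces of every possible inertia generator. Their values are divisible by almost the entire power of the discriminant that the geometry of numbers puts into their size. What remains is a fluctuation of order $\sqrt{n\Lambda}$. We know the dimension of this space, but not how it restricts to subvarieties, which is what the usual induction in the determinant method needs. Theorem \ref{thm:det} removes this difficulty by combining all stages of that induction into a single determinant.

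Several of the ideas have earlier sources. The determinant method is due to Bombieri and Pila \cite{BP}, and its $p$-adic form to Heath-Brown \cite{HB}; see also Salberger \cite{Salberger}. Imposing several filtrations on an auxiliary polynomial by a concentration inequality is a device of Roth \cite{Roth} and of Faltings and W\"ustholz \cite{FW}. Our nonvanishing argument uses Roth's generalized Wronskians, together with differentiation in parameters as in \cite{EKL}. Ramified primes are exploited, in a different way, in \cite{Bhargava,LO}, and the relation between eigenvalues of inertia and discriminants is studied in \cite{WY}.

We do not prove the uniform exponent conjecture of \cite{LO}, that $\#\mathcal F_n(X)\ll_n X^C$. The implied constants in the results above are not made effective. Theorem \ref{thm:artin} depends on the classification of finite simple groups, while Theorem \ref{thm:sqrt} does not.

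\subsection{Organization}
Section \ref{sec:prelim} collects standard facts. Section \ref{sec:det} develops the determinant method, and Section \ref{sec:sqrt} applies it to prove Theorem \ref{thm:sqrt}. Section \ref{sec:fields} bounds $\#\mathcal F_n(X)$, which takes care of large alternating groups. Section \ref{sec:groups} attaches permutation actions to primitive linear groups. Section \ref{sec:proofs} proves Theorem \ref{thm:artin} and Corollary \ref{cor:tori}.

\section{Preliminaries}\label{sec:prelim}

We regard $\overline\Q$ as a subfield of $\CC$ and write $|\mathfrak a|$ for the norm of an ideal. For a transitive group $G$ of degree $n$, a \emph{$G$-extension} of $k$ is a degree $n$ extension whose normal closure has Galois group $G$, as a permutation group on the $k$-embeddings.

\subsection{Discriminants and conductors}
For a permutation $g$ of $n$ points, let $\ind(g)$ be $n$ minus the number of cycles. If $\mathfrak p$ is tame in $K/k$, with inertia generated by $g$, then the relative discriminant has valuation $\ind(g)$ at $\mathfrak p$. For every prime $p$, the valuation $v_p(\Disc(K))$ is bounded in terms of $[K:\Q]$. If $\sigma$ is an $m$-dimensional Artin representation over $k$, its induction to $\Q$ has conductor $|\Disc(k)|^m|\mathfrak f(\sigma)|$.

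\begin{lemma}\label{lem:twists}
Let $k$ have degree $d$, and let $\sigma$ be an Artin representation over $k$. Suppose that $|\Disc(k)|\leq X$ and $|\mathfrak f(\sigma)|\leq X$. Then there are $O_d(X^7)$ characters $\chi$ with $|\mathfrak f(\sigma\otimes\chi)|\leq X$.
\end{lemma}
\begin{proof}
The local conductor exponent of a representation $V$ is $\int_{-1}^\infty\mathrm{codim}\,V^{I^t}\,dt$, where $I^t$ is the upper ramification filtration. If $\chi$ is nontrivial on $I^t$, then so is $\sigma$ or $\sigma\otimes\chi$. Hence $\mathfrak f(\chi)$ divides $\mathfrak f(\sigma)\mathfrak f(\sigma\otimes\chi)$ and has norm at most $X^2$. There are $O_d(X^4)$ such ideals, and each has a narrow ray class group of order $O_d(X^3)$.
\end{proof}

\subsection{Geometry of numbers}
Let $K$ have degree $N$. Number its embeddings, and for $\xi\in K$ let $x(\xi)\in\CC^N$ be the vector of conjugates and $\|\xi\|$ its sup norm. The successive minima $1=\lambda_1\leq\dots\leq\lambda_N$ of $\OO_K$ satisfy
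\begin{equation}\label{eqn:minima}
\lambda_1\cdots\lambda_N\ll_N|\Disc(K)|^{1/2},\qquad \lambda_N\ll_N|\Disc(K)|^{1/N},
\end{equation}
by Minkowski's second theorem and \cite[Theorem 3.1]{BSTTTZ}.

Take the linear form $x_i$ for each real embedding $i$, and the forms $x_i\pm x_{i'}$ for each conjugate pair $\{i,i'\}$. We call any ordering $\ell_1,\dots,\ell_N$ of these forms a \emph{frame}. As $K$ varies, only $O_N(1)$ frames occur.

\begin{lemma}\label{lem:davenport}
There are a frame and linearly independent $\omega_1,\dots,\omega_N\in\OO_K$ such that $|\ell_i(x(\omega_j))|\ll_N\lambda_i$ for all $i,j$.
\end{lemma}
\begin{proof}
Davenport's lemma \cite[Chapter IV, \S3]{Schmidt-book} says the following. Suppose that a lattice has minima $\lambda_i$ for the norm $\max|L_i|$, where the $L_i$ are independent real linear forms, and that $c_1\geq\dots\geq c_N>0$ with $c_i\lambda_i$ nondecreasing. Then, after reordering the $L_i$, the minima for $\max c_i|L_i|$ are $\asymp_N c_i\lambda_i$. On $K\otimes\mathbb R$, each of our forms is real or purely imaginary, and their maximum is comparable to $\|\cdot\|$. Take the $c_i$ to be the reciprocals of the minima.
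\end{proof}

\subsection{Invariants and varieties}
The next lemma is from \cite[\S4.1]{LO}. We include a short proof.

\begin{lemma}\label{lem:invariants}
If $G\subseteq S_n$ has a base of size $b$, then $\Z[x_1,\dots,x_n]^G$ contains $n$ algebraically independent elements of degree at most $\binom{b+2}{2}$.
\end{lemma}
\begin{proof}
Let the base be $\{1,\dots,b\}$. Take the orbit sums of $x_1\cdots x_i$ for $i\leq b$, and of $x_1^{b+1}x_2^b\cdots x_b^2x_i$ for $i>b$. Each of these monomials is lexicographically the largest in its orbit, and their exponent vectors are linearly independent.
\end{proof}

The \emph{degree} of a closed subset of affine space is the sum of the degrees of its components. By B\'ezout's inequality, polynomials of bounded degree cut out sets of bounded degree. Boundedness of the degree is also preserved by preimages, and by closures of images, under polynomial maps of bounded degree. A closed subset of $\Aff^N$ of dimension at most $j$ and degree $c$ contains at most $c|S|^j$ points of any finite grid $S^N$. We call this the \emph{grid bound}.

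\section{Bounds on integral points via an iterated determinant method}\label{sec:det}

Let $\Gamma\subseteq S_N$. A point $x\in\overline\Q^N$ is \emph{$\Gamma$-integral} if $f(x)\in\Z$ for every $f\in\Z[x_1,\dots,x_N]^\Gamma$. We consider a sequence of pairs $(A,R)$, where $A$ is a finite set of $\Gamma$-integral points and $R\to\infty$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to this sequence and may depend on any fixed data.

\begin{theorem}\label{thm:det}
Fix an integer $D\geq 100N$ and real numbers $\alpha,\beta\geq0$ and $0<\theta\leq1$. Fix linearly independent $F_1,\dots,F_h\in\Z[x_1,\dots,x_N]^\Gamma$ of degree at most $D$, with $h\geq\theta\binom{D+N}{N}$. Suppose that:
\begin{enumerate}[i)]
\item the points of $A$ have coordinates of absolute value at most $R^{O(1)}$;
\item every hypersurface of bounded degree contains $o(\#A)$ points of $A$;
\item every closed set of bounded degree and dimension at most $j$ contains at most $R^{\beta j+o(1)}$ points of $A$;
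\item there is a positive integer $q\leq R^{O(1)}$ such that, for all $x\in A$ and all $l$, the number $F_l(x)/q$ is an integer of absolute value at most $R^{\alpha D/N+o(1)}$.
\end{enumerate}
Here ii) and iii) are to hold uniformly for each fixed bound on the degree. Then
\[
\#A\leq R^{16\alpha+\beta\log(2/\theta)+o(1)}.
\]
\end{theorem}

\subsection{Cells and patterns}
Fix $\epsilon>0$ and put $J:=\log(2/\theta)$. Choose generators of the ring $\Z[x_1,\dots,x_N]^\Gamma$, and let $\pi\colon\Aff^N\to\Aff^M$ be the finite map they define. Then $\pi(A)\subseteq\Z^M$, and each $F_l$ is an integer polynomial in the coordinates of $\pi$. Put
\[
v(x):=(F_1(x)/q,\dots,F_h(x)/q)\in\Z^h .
\]

Divide the primes exceeding $R^\epsilon$ into consecutive blocks $\mathcal P_1,\mathcal P_2,\dots$ of $\lceil\log R\rceil$ primes each. For fixed $i$, the primes in $\mathcal P_i$ have size $R^{\epsilon+o(1)}$, and only $O(1)$ of them divide a given nonzero integer of size $R^{O(1)}$.

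For $C\subseteq A$, integers $i,u\geq0$, and $1\leq\kappa\leq h$, define
\[
S_i(C;\kappa,u)\subseteq\textstyle\bigwedge^\kappa\Q^h
\]
to be the span of those wedges $v(x^{(1)})\wedge\dots\wedge v(x^{(\kappa)})$, with all $x^{(l)}\in C$, that are divisible by a product of $u$ primes from $\mathcal P_{i+1}\cup\mathcal P_{i+2}\cup\cdots$. The primes need not be distinct. For $\kappa+\kappa'\leq h$, we have
\begin{equation}\label{eqn:wedge}
S_i(C;\kappa,u)\wedge S_i(C;\kappa',u')\subseteq S_i(C;\kappa+\kappa',u+u').
\end{equation}

These spaces decrease with $u$. For each $\kappa$, choose a basis of $S_i(C;\kappa,0)$, consisting of wedges as above, that contains a basis of every $S_i(C;\kappa,u)$. Let $\xi_i(C)$ list the coordinates of all these basis vectors, padded with zeros. It is an integer vector of fixed length, with entries of size $R^{O(1)}$.

A \emph{pattern} consists of integers $N\geq j_0\geq\dots\geq j_L\geq0$ and, for each $0\leq i\leq L$, the following data:
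\begin{itemize}
\item a list $g_i$ of $M-j_i$ polynomials in $\Z[z_i,y]$, where $y=(y_1,\dots,y_M)$ and $z_i$ stands for $i+1$ vectors of the same length as $\xi_i(C)$;
\item a maximal minor $\Delta_i$ of the matrix $\partial g_i/\partial y$, taken to be $1$ if the list is empty.
\end{itemize}
There are countably many patterns.

Given a pattern and $x\in A$, we attempt to construct \emph{cells} $A=C_0\supseteq C_1\supseteq\cdots$ containing $x$. Once $C_0,\dots,C_i$ are defined, set $z_i=(\xi_0(C_0),\dots,\xi_i(C_i))$. We say that $x$ \emph{passes step $i$} if $g_i(z_i,\pi(x))=0$ and some $p\in\mathcal P_{i+1}$ does not divide $q\Delta_i(z_i,\pi(x))$. For large $R$, the second condition just says that $\Delta_i(z_i,\pi(x))\neq0$. Taking the least such $p$, we put
\[
C_{i+1}:=\{x'\in C_i: g_i(z_i,\pi(x'))=0,\ \pi(x')\equiv\pi(x)\bmod p\}.
\]
The point $x$ \emph{follows} the pattern if it passes steps $0,\dots,L$.

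\begin{lemma}\label{lem:count}
A fixed pattern is followed by at most $R^{\epsilon(j_0+\dots+j_{L-1})+\beta j_L+o(1)}$ points of $A$. If $j_0<N$, it is followed by $o(\#A)$ points.
\end{lemma}
\begin{proof}
Fix $C_0,\dots,C_i$. By B\'ezout's theorem, the system $g_i(z_i,y)=0$ has $O(p^{j_i})$ solutions modulo $p$ with $\Delta_i\neq0$. So there are at most $R^{\epsilon j_i+o(1)}$ possibilities for $C_{i+1}$.

If $x$ passes step $i$, then $\pi(x)$ lies on a $j_i$-dimensional component of $g_i(z_i,y)=0$. Since $\pi$ is finite, all such $x$ lie in a closed set of bounded degree and dimension at most $j_i$. Apply iii) with $i=L$ for the first claim, and ii) with $i=0$ for the second.
\end{proof}

For $j\geq1$, let $\mu_j(\kappa)$ be the least possible sum of the degrees of $\kappa$ distinct monomials in $j$ variables.

\begin{lemma}\label{lem:gain}
If $x$ passes step $i$ and $j_i\geq1$, then
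\[
S_{i+1}(C_{i+1};\kappa,u)\subseteq S_i(C_i;\kappa,u+\mu_{j_i}(\kappa)).
\]
\end{lemma}
\begin{proof}
By the $p$-adic implicit function theorem, and because $p\nmid q$, there are vectors $c_\gamma\in\Z_p^h$ such that every $x'\in C_{i+1}$ satisfies $v(x')=\sum_\gamma c_\gamma t^\gamma$ for some $t\in(p\Z_p)^{j_i}$. When a wedge of $\kappa$ such vectors is expanded, only terms with distinct indices $\gamma$ survive. The wedge is therefore divisible by $p^{\mu_{j_i}(\kappa)}$. Finally, $p$ lies in $\mathcal P_{i+1}$, so it differs from the primes used to define $S_{i+1}$.
\end{proof}

Call a pattern \emph{cheap} if either $j_0<N$, or $j_L<J$ and
\begin{equation}\label{eqn:cheap}
\epsilon(j_0+\dots+j_{L-1})\leq16\alpha+N^2\epsilon.
\end{equation}

\begin{proposition}\label{prop:cheap}
Along any subsequence, choose a point from each set $A$. Then some cheap pattern is followed by infinitely many of the chosen points.
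\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:det}, assuming Proposition \ref{prop:cheap}]
Enumerate the cheap patterns. Suppose that, for every $m$, infinitely many of the sets $A$ contain a point following none of the first $m$ patterns. A diagonal choice of points then contradicts the proposition. So finitely many cheap patterns account for all of $A$ once $R$ is large. By Lemma \ref{lem:count},
\[
\#A\leq o(\#A)+R^{16\alpha+N^2\epsilon+\beta J+o(1)}.
\]
Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cheap}}

\emph{Step 1: the pattern.} Fix a nonprincipal ultrafilter on the subsequence; ``almost always'' refers to it. Let $\Omega$ be the corresponding ultrapower of $\overline\Q$, a field of characteristic $0$. The chosen points define a point $x\in\Omega^N$. Put $y=\pi(x)$.

Suppose that steps $0,\dots,i-1$ of a pattern have been constructed and are almost always passed. The vectors $z_i$ then define a vector over $\Omega$. Let $k_i\subseteq\Omega$ be the field generated by its entries, and put
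\[
j_i:=\mathrm{trdeg}\,k_i(y)/k_i=\mathrm{trdeg}\,k_i(x)/k_i.
\]
Choose a transcendence basis of $k_i(y)/k_i$ among the coordinates of $y$. Take the minimal polynomials of the other $M-j_i$ coordinates over the field it generates, and clear denominators. This gives a list $g_i$ vanishing at $(z_i,y)$, with a diagonal minor $\Delta_i$ that does not vanish there. So step $i$ is almost always passed, and the construction continues indefinitely. The fields $k_i$ increase, so the $j_i$ do not.

If $j_0<N$, we are done. Assume that $j_0=N$. We will prove \eqref{eqn:cheap} for every $L\geq1$ with $j_{L-1}\geq J$. As $J>0$, it follows that there is a least $L$ with $j_L<J$, and the pattern of this length is cheap. Fix, then, an $L\geq1$ with $j_{L-1}\geq J$, and put $K:=k_L(x)$.

\emph{Step 2: a Wronskian.} Choose a transcendence basis of $K/k_0$ by successively extending bases of $k_1,\dots,k_L$. The associated partial derivatives commute, and for each $i\leq L$ a subset of them is a basis of $\mathrm{Der}_{k_i}(K)$. These subsets are nested. The map $\partial\mapsto\partial x\in K^N$ has rank $j_i$ on $\mathrm{Der}_{k_i}(K)$. We can therefore select commuting derivations $\partial_1,\dots,\partial_N$ such that the vectors $\partial_lx$ are linearly independent and
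\begin{equation}\label{eqn:kills}
\partial_l(k_i)=0\quad\text{whenever }l\leq j_i.
\end{equation}

Let $\mathbf F:=(F_1(x),\dots,F_h(x))\in K^h$. We claim that the vectors $\partial^\gamma\mathbf F$ with $|\gamma|\leq D$ span $K^h$. If not, some nonzero $c\in K^h$ is orthogonal to all of them. The nonzero polynomial $P=\sum c_lF_l$ then vanishes to order greater than $D$ on the formal Taylor series $\sum_\gamma(\partial^\gamma x)T^\gamma/\gamma!$. This series has invertible linear term, so $P$ vanishes to order greater than $D$ at $x$. That is impossible, as $\deg P\leq D$.

Order $\NN^N$, where $0\in\NN$, by degree and then lexicographically. Let $E$ be the set of $\gamma$ for which $\partial^\gamma\mathbf F$ is not in the span of its predecessors. Then $\#E=h$, and $|\gamma|\leq D$ on $E$. Differentiating a linear relation shows that the complement of $E$ is closed under increasing a coordinate. Thus $E$ is a \emph{lower set}: it is closed under decreasing a positive coordinate.

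For a nonempty lower set $B\subseteq\NN^l$ with $l\leq N$ and $\#B\leq h$, define, up to sign,
\[
w(B):=\bigwedge_{\gamma\in B}\partial_1^{\gamma_1}\cdots\partial_l^{\gamma_l}\mathbf F.
\]
We have shown that $w(E)\neq0$.

\emph{Step 3: from derivatives to points.} Fix $i\leq L$, $\kappa$, and $u$. Almost always, the same positions in $\xi_i(C_i)$ give a basis of $S_i(C_i;\kappa,u)$. These positions define vectors with entries in $k_i$. Let $S_i(\kappa,u)\subseteq\bigwedge^\kappa K^h$ be their span.

Membership in a span is detected by the vanishing of minors. Hence the spaces $S_i(\kappa,u)$ inherit \eqref{eqn:wedge} and Lemma \ref{lem:gain}, and $\mathbf F\in S_L(1,0)$. By \eqref{eqn:kills}, the space $S_i(\kappa,u)$ is also stable under $\partial_l$ for $l\leq j_i$.

Let $B\subseteq\NN^l$ be a lower set as above, with $1\leq l\leq j_i$. Its nonempty slices $B_a:=\{\gamma\in\NN^{l-1}:(\gamma,a)\in B\}$ are lower sets. We claim that
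\begin{equation}\label{eqn:slices}
w(B_a)\in S_i(\#B_a,u_a)\text{ for all }a\quad\Longrightarrow\quad w(B)\in S_i\Big(\#B,\sum_au_a\Big).
\end{equation}
Indeed, by stability under $\partial_l$ and \eqref{eqn:wedge}, the space on the right contains every coefficient of the power series
\[
\bigwedge_ae^{aT\partial_l}w(B_a)=\pm\bigwedge_{(\gamma,a)\in B}e^{aT\partial_l}\partial^\gamma\mathbf F.
\]
For fixed $\gamma$, the values of $a$ that occur form an initial segment of $\NN$. We may therefore replace each $e^{aT\partial_l}$ by $(e^{T\partial_l}-1)^a$ without changing the wedge. The coefficient of $T^{\sum_a a\#B_a}$ is then $\pm w(B)$, which proves \eqref{eqn:slices}.

Now start from $\mathbf F\in S_L(1,0)$, and apply \eqref{eqn:slices} with $i=L$ for $l=1,\dots,j_L$. Then, for $i=L-1,\dots,0$ in turn, apply Lemma \ref{lem:gain} to the lower sets in $\NN^{j_{i+1}}$, followed by \eqref{eqn:slices} for $l=j_{i+1}+1,\dots,j_i$. We arrive at
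\[
w(E)\in S_0(h,u),\qquad u:=\sum_{i<L}\sum_\Phi\mu_{j_i}(\#\Phi),
\]
where $\Phi$ runs over the nonempty fibers of $E$ under the projection that forgets the first $j_{i+1}$ coordinates.

Since $w(E)\neq0$, the space $S_0(A;h,u)$ is almost always nonzero. Thus some nonzero determinant of $h$ vectors $v(x^{(l)})$ is divisible by a product of $u$ primes exceeding $R^\epsilon$. Comparing with iv), we obtain
\begin{equation}\label{eqn:upper}
\epsilon u\leq h\alpha D/N.
\end{equation}

\emph{Step 4: the size of $u$.} Consider $i<L$ with $j_{i+1}=j_i=:j$, so that $j\geq J$. Put
\[
a:=\left\lceil j\left(\frac{D}{e^2N}-1\right)\right\rceil\geq\frac{jD}{8N}.
\]
The number of monomials in $j$ variables of degree less than $a$ is
\[
\binom{a-1+j}{j}\leq\left(\frac{D}{eN}\right)^j\leq\frac\theta2\left(\frac DN\right)^j.
\]
The number of fibers $\Phi$ is at most $\binom{D+N-j}{N-j}\leq(N/D)^j\binom{D+N}{N}$. The product of these two bounds is at most $h/2$. Since $\mu_j(\kappa)\geq a\big(\kappa-\binom{a-1+j}{j}\big)$, we find
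\[
\sum_\Phi\mu_j(\#\Phi)\geq\frac{ah}{2}\geq\frac{hjD}{16N}.
\]
By \eqref{eqn:upper}, these indices $i$ contribute at most $16\alpha$ to the left side of \eqref{eqn:cheap}. There are at most $N$ other indices, and each contributes at most $N\epsilon$. This proves \eqref{eqn:cheap}, and with it the proposition. \qed

\section{Bounds on extensions with restricted ramification}\label{sec:sqrt}

In this section we prove Theorem \ref{thm:sqrt}. With its notation, put
\[
N:=nd,\qquad\Gamma:=G\wr S_d\subseteq S_N,\qquad\delta:=\sqrt{12n\Lambda}.
\]
Note that $\Lambda\geq\log2$, $N\leq e^\Lambda$, and $|\Gamma|\leq e^{d\Lambda}$.

\subsection{Invariants with prescribed vanishing}
The group $\Gamma$ permutes $d$ blocks of $n$ coordinates. For $g\in\Gamma$, let $s(g)$ be the number of blocks that $g$ does not fix pointwise. For $0<t\leq1$, let $U(g,t)\subseteq\CC^N$ be the sum of the eigenspaces of $g$ with eigenvalues $e^{2\pi i\vartheta}$, $0\leq\vartheta<t$, and let $c(g,t)$ be its codimension. Considering each cycle separately, we see that
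\begin{equation}\label{eqn:age}
\int_0^1c(g,t)\,dt=\frac{\ind(g)}2.
\end{equation}
Fix a frame $\ell_1,\dots,\ell_N$, and put $U_c:=\{\ell_1=\dots=\ell_c=0\}$.

\begin{lemma}\label{lem:system}
For all large $D$, there are at least $\frac1{2|\Gamma|}\binom{D+N}N$ linearly independent polynomials $F\in\Z[x_1,\dots,x_N]^\Gamma$ of degree at most $D$ such that, for every $g\in\Gamma$:
\begin{enumerate}[a)]
\item $F$ vanishes along $U(g,t)$ to order at least $\frac DN(c(g,t)-\delta s(g))$, for $0<t\leq1$;
\item $F$ vanishes along $gU_c$ to order at least $\frac DN(c-\delta d)$, for $1\leq c<N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose polynomials $u_1,\dots,u_{|\Gamma|}$ forming a basis of $\Q(x)$ over $\Q(x)^\Gamma$, and let $D_1$ be their largest degree. Let $V$ be the space of complex polynomials of degree at most $D-D_1$.

Consider a subspace of $\CC^N$ of codimension $c$, and let $0<\eta<c$. Vanishing along it to order $\frac DN(c-\eta)$ excludes the monomials whose degree in $c$ suitable coordinates is smaller than this. As $D\to\infty$, the proportion of such monomials tends to the probability that $c$ given coordinates of a uniform point of the simplex $\{t\in\mathbb R_{\geq0}^N:\sum t_i\leq1\}$ have sum less than $(c-\eta)/N$. This sum is distributed as the $c$-th smallest of $N$ independent uniform variables on $[0,1]$. The limit is therefore the probability that a binomial variable of mean $c-\eta$ is at least $c$. By Chernoff's inequality, it is at most $\exp(-\eta^2/2c)$. If $\eta\geq c$, the condition is vacuous.

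There are at most $(d|G|)^s=e^{s\Lambda}$ elements $g$ with $s(g)=s\geq1$. Each gives at most $ns\leq e^{s\Lambda}$ proper subspaces $U(g,t)$, all of codimension at most $ns$. Condition b) involves at most $N|\Gamma|\leq e^{2d\Lambda}$ subspaces. So the codimension in $V$ of the subspace $V'$ defined by a) and b), divided by $\dim V$, is at most
\[
\sum_{s\geq1}e^{2s\Lambda}e^{-6s\Lambda}+e^{2d\Lambda}e^{-6d\Lambda}+o(1)\leq\frac1{15}+\frac1{16}+o(1).
\]
Hence $\dim V'\geq\frac12\binom{D+N}N$ for large $D$.

The conditions are permuted by $\Gamma$. They are also permuted by Galois conjugation, which replaces $g$ by another generator of $\langle g\rangle$. Thus $V'$ is defined over $\Q$. The map
\[
f\longmapsto\Big(\sum_{g\in\Gamma}g(u_if)\Big)_{1\leq i\leq|\Gamma|}
\]
is injective on its rational points, because the trace form is nondegenerate. Each component is an invariant of degree at most $D$ satisfying a) and b). The space of such invariants therefore has dimension at least $\dim V'/|\Gamma|$, and it remains to clear denominators.
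\end{proof}

\subsection{Values at small integers}
Let $K/k$ be an extension counted by Theorem \ref{thm:sqrt}. Number its $k$-embeddings $\sigma_1=\mathrm{id},\dots,\sigma_n$ so that $\mathrm{Gal}(\overline\Q/k)$ acts through $G$. Choose $\tau_1=1,\dots,\tau_d\in\mathrm{Gal}(\overline\Q/\Q)$ restricting to the distinct embeddings of $k$. Then $\mathrm{Gal}(\overline\Q/\Q)$ permutes the embeddings $\tau_a\sigma_i$ through $\Gamma$. With this numbering, $x(\xi)$ is $\Gamma$-integral for every $\xi\in\OO_K$.

The discriminant of $K$ divides $cR^n$ for some positive integer $c$ depending only on $N$. In particular, \eqref{eqn:minima} gives
\begin{equation}\label{eqn:lambda}
\lambda_N\ll R^{1/d}.
\end{equation}
Suppose that Lemma \ref{lem:davenport} holds for $K$ with our fixed frame. Define
\[
q:=\prod_{p\nmid|\Gamma|}p^{\lceil m_p\rceil},\qquad m_p:=\max\left\{0,\frac DN\left(\frac{v_p(\Disc(K))}2-2\delta v_p(R)\right)\right\}.
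\]

\begin{lemma}\label{lem:values}
Let $F$ be as in Lemma \ref{lem:system}. Let $x=x(\sum c_j\omega_j)$, where the $c_j$ are integers with $1\leq c_j\leq T$. Then $F(x)/q$ is an integer, and
\[
|F(x)/q|\ll_{F,D,N}T^DR^{3\delta D/N}.
\]
\end{lemma}
\begin{proof}
Let $p\nmid|\Gamma|$. Embed $\overline\Q$ in $\overline\Q_p$, and let $\OO$ be the ring of integers of the maximal unramified extension of $\Q_p$. The ramification at $p$ is tame, of some order $r$ in the normal closure, so
\[
x=\sum_{a=0}^{r-1}p^{a/r}x^{(a)}\qquad\text{with }x^{(a)}\in\OO^N.
\]
The inertia generator that multiplies $p^{1/r}$ by $e^{2\pi i/r}$ acts on $x$ as some $g\in\Gamma$. Comparing coefficients gives $gx^{(a)}=e^{2\pi ia/r}x^{(a)}$.

Since $p\nmid r$, the module $\OO^N$ has a basis of eigenvectors of $g$, with eigenvalues $e^{2\pi i\vartheta_l}$, $0\leq\vartheta_l<1$. In these coordinates, $F$ has coefficients in $\OO$, and the $l$-th coordinate of $x$ has valuation at least $\vartheta_l$. By a) and \eqref{eqn:age}, every exponent vector $\gamma$ occurring in $F$ satisfies
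\[
\sum_l\gamma_l\vartheta_l=\int_0^1\sum_{\vartheta_l\geq t}\gamma_l\,dt\geq\frac DN\left(\frac{\ind(g)}2-\delta s(g)\right).
\]
Here $\ind(g)=v_p(\Disc(K))$. The element $g$ moves at most $2v_p(\Disc(k))$ blocks. A block that it preserves without fixing pointwise corresponds to an unramified embedding of $k$ whose prime $\mathfrak p$ ramifies in $K$. Each such $\mathfrak p$ divides $\mathfrak r$ and accounts for $v_p(|\mathfrak p|)$ embeddings. Therefore $s(g)\leq2v_p(R)$, and $q$ divides $F(x)$.

Next, expand $F$ in the frame. By b), every exponent vector satisfies $\gamma_{c+1}+\dots+\gamma_N\leq\frac DN(N-c+\delta d)$. Since $\lambda_1=1$, summation by parts gives
\[
\sum_i\gamma_i\log\lambda_i=\sum_{c=1}^{N-1}(\gamma_{c+1}+\dots+\gamma_N)\log\frac{\lambda_{c+1}}{\lambda_c}\leq\frac DN\Big(\sum_i\log\lambda_i+\delta d\log\lambda_N\Big).
\]
As $|\ell_i(x)|\ll T\lambda_i$, we deduce from \eqref{eqn:minima} and \eqref{eqn:lambda} that
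\[
|F(x)|\ll T^D\big(|\Disc(K)|^{1/2}R^\delta\big)^{D/N}.
\]
Finally, $q\gg(|\Disc(K)|^{1/2}R^{-2\delta})^{D/N}$, because the primes dividing $|\Gamma|$ contribute a bounded factor to the discriminant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sqrt}}
Suppose that the theorem fails for some $G$ and $d$. Take a sequence of pairs $(k,\mathfrak r)$ along which the ratio of the count to the claimed bound tends to infinity. By Hermite's theorem, $R\to\infty$. There are $R^{o(1)}$ possible values of $\Disc(K)$ and $O(1)$ frames. At the cost of a factor $R^{o(1)}$, we keep only the extensions with one value of each. Passing to a subsequence, we may assume that the frame is constant. Fix $D\geq100N$ and polynomials $F_l$ as in Lemma \ref{lem:system}.

Let $f_1,\dots,f_n$ be given by Lemma \ref{lem:invariants}, and put $w:=\binom{b+2}2\leq3b^2$. Let $\phi\colon\Aff^N\to\Aff^N$ apply $(f_1,\dots,f_n)$ to each block. Its Jacobian is a nonzero polynomial.

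Put $T:=\lceil\log R\rceil$. Each extension gives $T^N$ points as in Lemma \ref{lem:values}. They form a grid in suitable linear coordinates, so a hypersurface of bounded degree contains $O(T^{N-1})$ of them. Discard the points with two equal coordinates and those where the Jacobian of $\phi$ vanishes. Each remaining point determines its extension. Let $A$ be the set of remaining points, over all the extensions kept.

Hypotheses i) and ii) of Theorem \ref{thm:det} are now clear. By Lemma \ref{lem:values}, hypothesis iv) holds with $\alpha=3\delta$.

To check iii), note that for $x\in A$ the vector $\phi(x)$ lists the conjugates of $n$ elements of $\OO_k$, each of size at most $R^{w/d+o(1)}$. Their coordinates in a reduced basis of $\OO_k$ obey the same bound. Hence there is an invertible linear map $\psi$, depending on $k$, such that $\psi\phi(A)$ consists of integer vectors of size at most $R^{w/d+o(1)}$. By B\'ezout's theorem, $\psi\phi$ is at most $w^N$-to-one on $A$. Applying the grid bound to the closure of the image of a closed set, we obtain iii) with $\beta=w/d$.

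Theorem \ref{thm:det}, with $\theta=1/(2|\Gamma|)$, gives
\[
\#A\leq R^{48\delta+(w/d)\log(4|\Gamma|)+o(1)}.
\]
But $48\delta<167\sqrt{n\Lambda}$ and $\log(4|\Gamma|)\leq3d\Lambda$, which contradicts the choice of the sequence. \qed

\section{Bounds on fields of given degree}\label{sec:fields}

Theorem \ref{thm:sqrt} is weak for $A_n$ and $S_n$, whose bases are large. For these groups we use tuples of integers, following \cite{EV}. Where \cite{Couveignes,LOT} interpolate at double points, we interpolate at points of high multiplicity.

\begin{theorem}\label{thm:fields}
For $n\geq2$, we have $\#\mathcal F_n(X)\ll_nX^{30\lceil\log_2n\rceil}$.
\end{theorem}
\begin{proof}
Put $r:=\lceil\log_2n\rceil$. Choose $i_0\geq1$ so that $s:=2^{i_0}r$ exceeds $(5/4)^{i_0}n\binom{2r-1}{r}$. Call a set of $n$ distinct points of $\Aff^r$, with ideal $I$, \emph{regular} if the polynomials of degree at most $3m$ surject onto the quotient by $I^m$ for every $m$ with $r\leq m\leq s$.

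Any $n$ vertices of $\{0,1\}^r$ form a regular set. Indeed, the ideal of the whole cube is generated by the $x_i^2-x_i$, and the polynomial ring is spanned by products of these with multilinear monomials. The quotient by the $m$-th power of this ideal is thus spanned in degree at most $2(m-1)+r$.

Regularity is a maximal rank condition. Multiply together suitable minors, their images under $S_n$, and the discriminant of the first coordinates. This gives a nonzero symmetric integer polynomial $\Xi$ on $(\Aff^r)^n$ whose nonvanishing, over any field, implies that the points have distinct first coordinates and are regular.

Put $H:=X^{1/n}$, which we may assume is large in terms of $n$. By \eqref{eqn:minima} and the grid bound, each $K\in\mathcal F_n(X)$ has a tuple $\xi\in\OO_K^r$ of size $O_n(H)$ at whose conjugates $\Xi$ is nonzero. This value is an integer of size $H^{O_n(1)}$. It is therefore prime to one of the first $O_n(1)$ primes $p>H^{30}$.

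Evaluation at $\xi$ then gives a surjection $\F_p[x_1,\dots,x_r]\to\OO_K/p$, whose kernel $\overline I$ is the ideal of a regular set. The image of $x_1$ generates the quotient, so there are at most $p^{nr}\ll_nX^{30r}$ possibilities for $\overline I$. It suffices to show that $s$ pairwise nonisomorphic fields $K_1,\dots,K_s$ cannot give the same pair $(p,\overline I)$.

Suppose that they do. Let $\OO:=\prod\OO_{K_i}$, and let $B\subseteq\OO$ be the image of $\Z[x_1,\dots,x_r]$. By the Chinese remainder theorem, $B$ has full rank $ns$. Let $I\subseteq B$ be the ideal generated by $p$ and the lifts of $\overline I$. Then $I\subseteq p\OO$, so $I$ is nilpotent modulo $pB$. Hence
\[
h(m):=\dim_{\F_p}B/(pB+I^m)
\]
increases strictly until it reaches $ns$. In particular $h(s)\geq s$, while $h(r)\leq n\binom{2r-1}r$.

Let $m=2^ir$ with $1\leq i\leq i_0$. Let $L\subseteq B$ be the image of the polynomials of degree at most $3m$, and let $t$ be its rank. By regularity, $t\geq h(m)$.

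The finite abelian $p$-group $B/I^{m/2}$ is generated by $h(m/2)$ elements. The same is then true of the image of $L$ in $\OO/p^{m/2}\OO$, which is a subquotient. So at least $t-h(m/2)$ of the $t$ elementary divisors of $L\subseteq\OO$ are divisible by $p^{m/2}$.

The saturation of $L$ in $\OO$ has covolume $\gg_n1$, since nonzero elements of $\OO$ have length at least $1$. On the other hand, $L$ contains $t$ independent vectors of length $O_n(H^{3m})$. Therefore
\[
H^{15m(t-h(m/2))}\ll_nH^{3mt}.
\]
For large $H$, this forces $h(m)\leq t\leq\frac54h(m/2)$. Iterating, we get $s\leq h(s)\leq(5/4)^{i_0}h(r)$, contrary to the choice of $i_0$.
\end{proof}

\section{Permutation actions of primitive linear groups}\label{sec:groups}

An irreducible linear group is \emph{primitive} if its representation is not induced from a proper subgroup. For $g\in\mathrm{GL}_m(\CC)$ of finite order, put
\[
\nu(g):=\min_{\lambda\in\CC}\mathrm{rank}(g-\lambda).
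\]
On a finite group, $\nu$ is subadditive and invariant under conjugation and multiplication by scalars. Moreover,
\begin{equation}\label{eqn:nu}
\mathrm{rank}([g,x]-1)\leq2\nu(g),\qquad|\mathrm{tr}\,g|\geq m-2\nu(g).
\end{equation}

All implied constants in this section are absolute. We use four known results.
\begin{enumerate}[(G1)]
\item A finite subgroup of $\mathrm{GL}_m(\CC)$ acts on a set of size $O(m^2)$ with abelian kernel (Nikolov and Pyber \cite{NP}).
\item If a nonabelian simple group $S$ is not alternating and has a nontrivial complex projective representation of degree $m$, then $\log|\mathrm{Aut}(S)|\ll(\log m)^2$. This follows from the classification and the bounds of Landazuri and Seitz \cite{LandazuriSeitz}.
\item There is an absolute $c<1$ such that $|\chi(g)|\leq c\chi(1)$ for every nontrivial irreducible character $\chi$ and noncentral element $g$ of a quasisimple group of Lie type (Gluck \cite{Gluck1,Gluck2}).
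\item If $\mathcal C$ is a nontrivial conjugacy class of a nonabelian simple group $S$, then every element of $S$ is a product of $O(\log|S|/\log|\mathcal C|)$ elements of $\mathcal C$ (Liebeck and Shalev \cite{LiebeckShalev}).
\end{enumerate}

\begin{proposition}\label{prop:groups}
Let $G\subseteq\mathrm{GL}_m(\CC)$ be finite and primitive, with center $Z$. There are transitive $G/Z$-sets $\Omega_i$, with faithful union, and integers $m_i\geq2$ with $\sum m_i\leq m$, such that each $i$ satisfies one of the following. Here $G_i$ is the group induced on $\Omega_i$.
\begin{enumerate}[(A)]
\item We have $|\Omega_i|\leq2m_i$, and every $g\in G$ moves $O(|\Omega_i|\nu(g)/m)$ points of $\Omega_i$.
\item We have $|\Omega_i|\ll m_i^2$ and $\log|G_i|\ll(\log m_i)^2$, and every $g\in G$ acting nontrivially on $\Omega_i$ has $\nu(g)\gg m$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Clifford's theorem, normal subgroups of $G$ act isotypically, so abelian normal subgroups are scalar. We choose normal subgroups $N_1,N_2,\dots$ successively. If the common centralizer of those already chosen is larger than $Z$, take $N_i$ inside it with $N_i/Z$ a minimal normal subgroup of $G/Z$. Each $N_i$ is nonabelian, so the process ends with $\bigcap C_G(N_i)=Z$.

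The linear span of $N_i$ is a matrix algebra $M_{m_i}(\CC)$ with $m_i\geq2$. These algebras commute, so $\prod m_i$ divides $m$, and hence $\sum m_i\leq m$. The group $G_i:=G/C_G(N_i)$ embeds in $\mathrm{PGL}_{m_i}(\CC)$. It suffices to find a faithful transitive $G_i$-set satisfying (A) or (B).

Write $N=N_i$ and $\overline N=N/Z$. In each case below, $\overline N$ is the unique minimal normal subgroup of $G_i$. So any orbit on which $\overline N$ acts nontrivially is faithful.

\emph{Case 1: $\overline N$ is an elementary abelian $p$-group.} As $Z(N)=Z$, the commutator is a nondegenerate alternating form on $\overline N$. Thus $|\overline N|=p^{2a}$ and $m_i=p^a$ for some $a$. The automorphisms of $N$ that are trivial on $Z$ and on $\overline N$ have the form $x\mapsto\chi(x)x$, and are inner. Hence $\overline N$ is self-centralizing in $G_i$, and $G_i/\overline N\subseteq\mathrm{Sp}_{2a}(\F_p)$. In particular, $\log|G_i|\ll(\log m_i)^2$.

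If $p=2$, let $G_i$ act by conjugation on the $2m_i^2$ elements $x\in\CC^\times N$ with $x^2=1$. If $p$ is odd, the Heisenberg group $\CC^\times N$ has exactly $m_i^2$ automorphisms that fix the scalars and induce $-1$ on $\overline N$. Let $G_i$ act on these by conjugation. In both cases $\overline N$ acts nontrivially.

If $g\notin C_G(N)$, then some commutator $h=[g,x]\in N$ is nontrivial. Either $h$ is scalar, or it is conjugate to $\zeta h$ with $\zeta\neq1$. Either way, $\mathrm{rank}(h-1)\geq m/2$. By \eqref{eqn:nu}, we get $\nu(g)\geq m/4$, so (B) holds.

In the remaining cases, $\overline N=T_1\times\dots\times T_a$ with every $T_l$ isomorphic to a nonabelian simple group $S$. Then $N$ is the central product of $Z$ and quasisimple covers $Q_l$ of the $T_l$, which $G$ permutes transitively. Each $Q_l$ acts isotypically, with constituents of a common degree $m_0\geq2$, and $m_i=m_0^a$. An element centralizing $\overline N$ centralizes the perfect groups $Q_l$. So $G_i\subseteq\mathrm{Aut}(S)\wr S_a$.

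\emph{Case 2: $S$ is not $A_k$ with $k\geq100$.} By (G2),
\[
\log|G_i|\ll a(\log m_0)^2+a\log a\ll(\log m_i)^2.
\]
Apply (G1) to the preimage of $G_i$ in $\mathrm{SL}_{m_i}(\CC)$, and pass to the set of orbits of the scalar subgroup. This is a $G_i$-set of size $O(m_i^2)$. If $\overline N$ acted trivially on it, the preimage of $\overline N$ would act on each scalar orbit through the scalars. It would then be solvable, which it is not.

If $g$ is nontrivial in $G_i$, then some double commutator $[[g,x],y]$ is a nontrivial element of one $T_l$. A lift $h\in Q_l$ satisfies $\nu(h)\leq4\nu(g)$. If $S$ is of Lie type, then (G3) and \eqref{eqn:nu} give $\nu(h)\gg m$. For the finitely many other $S$, the degree $m_0$ is bounded and $\nu(h)\geq m/m_0$. So (B) holds.

\emph{Case 3: $S=A_k$ with $k\geq100$.} Let $\Omega_i$ consist of $a$ copies of $\{1,\dots,k\}$, with the natural action of $G_i\subseteq S_k\wr S_a$. It is classical that $m_0\geq k-1$, so $|\Omega_i|=ak\leq2m_i$.

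Suppose that $g$ moves $t\geq1$ points of the $l$-th copy. For each such point $\omega$, a uniformly random $x\in T_l$ satisfies $gx\omega=xg\omega$ with probability at most $1/(k-1)$. So some commutator $[g,x]\in\overline N$ moves at least $t/2$ points of that copy. Repeating this, we obtain $h=[[g,x],y]\in T_l$ that moves $t'\geq t/4$ points and has $\nu(h)\leq4\nu(g)$.

On its support, $h$ has at most $t'/2$ cycles, and so has a centralizer of order at most $k^{t'/2}$. Its class in $A_k$ therefore has at least $\frac12(\sqrt k/e)^{t'}$ elements. By (G4) and subadditivity, every element of $Q_l$ has $\nu\ll(k/t)\nu(g)$.

By the orthogonality relations, some element of $Q_l$ has trace of absolute value at most $m/m_0$. By \eqref{eqn:nu}, it has $\nu\geq m/4$. Hence $t\ll k\nu(g)/m$. Summing over the copies gives (A).
\end{proof}

\section{Proofs of the results from the introduction}\label{sec:proofs}

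\subsection{Proof of Theorem \ref{thm:artin}: Bounds on Artin representations}
Implied constants in exponents are absolute here. Conductors are multiplicative in direct sums. After a dyadic decomposition, which costs a factor $O_n((\log 2X)^n)$, it therefore suffices to bound the number of irreducible $\rho$ of dimension at most $n$.

Such a $\rho$ is induced from a primitive representation $\sigma$ of dimension $m$ over a field $k$ of degree $d$. Here $md\leq n$ and
\begin{equation}\label{eqn:conductor}
|\Disc(k)|^m|\mathfrak f(\sigma)|\leq X.
\end{equation}
By Theorem \ref{thm:fields}, there are $\ll_nX^{O(\log n)}$ choices for $k$. Fix $k$ and $m$.

Apply Proposition \ref{prop:groups} to the image $G$ of $\sigma$. The order of $G/Z$ is bounded in terms of $n$, so we may also fix the integers $m_i$, the permutation groups $G_i$, and their types. Each $\Omega_i$ gives a $G_i$-extension $K_i/k$. The compositum of their normal closures is the field cut out by the projectivization of $\sigma$.

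Let $\mathfrak p$ be a prime of $k$ not dividing $|G/Z|$. The image of inertia in $G/Z$ is cyclic. Choose $g$ in the image of inertia in $G$ that maps to a generator. Then
\begin{equation}\label{eqn:local}
v_{\mathfrak p}(\mathfrak f(\sigma))\geq\mathrm{rank}(g-1)\geq\nu(g).
\end{equation}
The remaining primes contribute only factors $O_n(1)$ below.

Suppose that $i$ has type (A). By \eqref{eqn:local}, the relative discriminant of $K_i/k$ has valuation $\ll m_iv_{\mathfrak p}(\mathfrak f(\sigma))/m$ at $\mathfrak p$. With \eqref{eqn:conductor}, this gives $|\Disc(K_i)|\ll_nX^{O(m_i/m)}$. As $[K_i:\Q]\leq2n$, Theorem \ref{thm:fields} leaves
\begin{equation}\label{eqn:choices}
\ll_nX^{O((m_i/m)\log n)}
\end{equation}
choices for $K_i$.

Suppose that $i$ has type (B), and let $\mathfrak r$ be the product of the primes that ramify in $K_i/k$. By \eqref{eqn:conductor} and \eqref{eqn:local},
\[
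R=|\Disc(k)|\cdot|\mathfrak r|\ll_nX^{O(1/m)}.
\]
In particular, there are $\ll_nX^{O(1/m)}$ choices for $\mathfrak r$. The group $G_i$ has a base of size $b\leq\log_2|G_i|\ll(\log m_i)^2$, and
\[
\Lambda=\log(d|G_i|)\ll\log n+(\log m_i)^2.
\]
The exponent of $R$ in Theorem \ref{thm:sqrt} is therefore
\[
\ll m_i\sqrt\Lambda+(\log m_i)^4\Lambda\ll m_i\log n.
\]
So \eqref{eqn:choices} holds in this case too.

Since $\sum m_i\leq m$, there are $\ll_nX^{O(\log n)}$ choices for the field cut out by the projectivization of $\sigma$. Its Galois group over $k$ has bounded order, and so has $O_n(1)$ projective representations of degree $m$ up to conjugacy. Two representations with the same projectivization differ by a character. By Lemma \ref{lem:twists}, each projectivization arises from $O_n(X^7)$ representations satisfying \eqref{eqn:conductor}. This completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:tori}: Bounds on algebraic tori}
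A torus is determined by its character lattice, and its conductor is that of the associated complex representation. That representation determines the splitting field. There are finitely many conjugacy classes of finite subgroups of $\mathrm{GL}_n(\Z)$, so each splitting field belongs to $O_n(1)$ tori of dimension $n$. Now apply Theorem \ref{thm:artin}. \qed

\end{document}
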